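\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\renewcommand{\d}{{\mathrm d}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Li}{\operatorname{Li}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\begin{document}

\title{The $p$-adic regulator of modular units and~irrational~$L$-values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $5$-adic $L$-function of an elliptic curve of conductor~15 and the
$17$-adic $L$-function of an elliptic curve of conductor~17 take irrational values at $s=0$
and $s=2$. The $p$-adic regulator of two modular units expresses these values through
hypergeometric series, which are then treated by means of Hankel determinants.
\end{abstract}

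\maketitle

\section{Introduction}
\label{s1}

After C.~Deninger \cite{De97}, D.~Boyd \cite{B98} and F.~Rodriguez-Villegas \cite{RV99}, one expects
the Mahler measure of the left-hand side of
\begin{equation}
k+x+\frac1x+y+\frac1y=0,\qquad k^2\in\Z\setminus\{0,16\},
\label{curve}
\end{equation}
to be a rational multiple of $L(E,2)/\pi^2$, where $E$ is a suitable model of the curve
\eqref{curve} over~$\Q$. When $x$ and $y$ can be taken to be modular units, the Mellit--Brunault
formula in W.~Zudilin's paper \cite{Zu14} supplies a proof. Such an evaluation turns the $L$-value into
a hypergeometric quantity, so it becomes reasonable to ask about its irrationality.
C.~Koutschan and Zudilin \cite{KZ21} realised a normalisation of $L(E,2)$ in conductor~15 as an
Ap\'ery limit in this way, without obtaining an irrationality result. Here we carry the programme
through $p$-adically.

\medskip
Let $E/\Q$ be an elliptic curve of conductor $N$, where
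$$
(N,p)=(15,5)\quad\text{or}\quad(17,17),
$$
and let $f=\sum_{n\ge1}a_nq^n$, $q=\exp(2\pi i\tau)$, be its newform. In both cases $a_p=1$.
With $\Omega^-$ a nonzero rational multiple of the absolute value of the imaginary period of~$E$, the modular symbols
$$
[c]:=\frac1{\Omega^-}\Im\biggl(2\pi i\int_{i\infty}^cf(\tau)\,\d\tau\biggr),\qquad c\in\Q,
$$
are rational numbers with bounded denominators. The rule $\mu(t+p^r\Z_p)=[t/p^r]$ defines the odd
part of the measure underlying the $p$-adic $L$-function of~$E$ \cite{MTT86}. For an even integer $s$ we write
$$
L_p(E,s):=\int_{\Z_p^\times}t^{s-1}\,\d\mu(t)
=\lim_{r\to\infty}\sum_{\substack{0<t<p^r\\p\nmid t}}t^{s-1}\Bigl[\frac t{p^r}\Bigr]\in\Q_p.
$$
This number is usually denoted $L_p(E,\omega^{s-1},s)$, with $\omega$ the Teichm\"uller character.
The values $L_p(E,0)$ and $L_p(E,2)$ are the $p$-adic counterparts of $L'(E,0)$ and $L(E,2)$.

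\begin{theorem}
\label{th1}
For $(N,p)=(15,5)$ and $(17,17)$, the numbers $L_p(E,0)$ and $L_p(E,2)$ are irrational.
Moreover, if $\xi$ is any of them, then
$$
\Bigl|\xi-\frac ab\Bigr|_p>\max\{|a|,|b|\}^{-28}
$$
for all but finitely many fractions $a/b$.
\end{theorem}

Irrationality theorems for values of Kubota--Leopoldt $L$-functions were obtained by F.~Calegari
\cite{Ca05}, F.~Beukers \cite{Be08} and others; see \cite{LSZ25} for a recent one. We know of no
such result in the literature for a non-critical $L$-value, complex or $p$-adic, of an elliptic curve
without complex multiplication.

Theorem~\ref{th1} follows from two statements about the series
$$
F(w):={}_2F_1\bigl(\tfrac12,\tfrac12;1;w\bigr)=\sum_{n\ge0}\binom{2n}n^2\Bigl(\frac w{16}\Bigr)^n,
\qquad
R(w):=\int_0^w\frac{F(u)}{1-u}\,\d u.
$$
For odd $p$ both converge when $|w|_p<1$, and all their values below are $p$-adic.
We will see that $[1/5]\ne0$ for $N=15$ and $[3/17]\ne0$ for $N=17$.

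\begin{theorem}
\label{th2}
Scale $\Omega^-$ so that $[1/5]=1$ if $N=15$, and $[3/17]=1$ if $N=17$. Then, respectively,
\begin{align*}
L_5(E,0)&=3L_5(E,2)=\frac{12}{25}\,\frac{R(25/9)}{F(25/9)},
\\
L_{17}(E,0)&=L_{17}(E,2)=\frac8{17}\,\frac{R(17)}{F(17)}.
\end{align*}
\end{theorem}

\begin{theorem}
\label{th3}
Let $p^e>16$ be a power of any odd prime~$p$. Put $M=p^e-16$, $w=p^e/M$ and
$$
\gamma:=\begin{cases}
\log\log16-\frac{13}{16}&\text{if $M=1$},\\[1mm]
\log2+\frac16\log M-\frac{13}{16}&\text{if $M\ge3$},
\end{cases}
$$
so that $\gamma>0$. Then $F(w)$, $F'(w)$ and $R(w)$ are linearly independent over~$\Q$.
More precisely, if $\vartheta>2\gamma^{-1}\log p^e$, then
$$
|aF(w)+bF'(w)-cR(w)|_p>h^{-\vartheta}
$$
for all $a,b,c\in\Z$ with $h=\max\{|a|,|b|,|c|\}$ sufficiently large.
\end{theorem}

For $p^e=17$ and $25$ we have $w=17$ and $25/9$, and $\gamma=0.2072\ldots$ and $0.2468\ldots$.
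In both cases $2\gamma^{-1}\log p^e<27.4$, so Theorems~\ref{th2} and~\ref{th3} imply Theorem~\ref{th1}.

Theorem~\ref{th2} is an explicit $p$-adic Beilinson formula. General formulas of this kind are due to
R.~Coleman and E.~de~Shalit \cite{CS88}, F.~Brunault \cite{Br10}, and M.~Bertolini and H.~Darmon \cite{BD14}.
Hypergeometric versions at primes of good reduction are studied in \cite{As18,AC20,Ro26}.
Our primes are of multiplicative reduction, which is why convergent series appear, and the proof
we give is elementary. For very large $p^e$, the independence in Theorem~\ref{th3} is within the reach of
E.~Bombieri's theory of $G$-functions \cite{Bo81}. The point of the theorem is that it includes the two
small values for which modular units are available.

The proofs run as follows. We attach a $p$-adic differential form to two modular units and compute
the limit of its coefficients at $q^{p^r}$ in two ways. Deforming \eqref{curve} to a nodal curve gives $R/F$,
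while counting edges of the Farey tessellation gives modular symbols.
A linear relation among $F(w)$, $F'(w)$ and $R(w)$ would make a solution $H$ of a hypergeometric
equation, with rational Taylor coefficients, converge $p$-adically beyond a singular point.
This use of overconvergence follows \cite{Ca05,CDT24}. We exclude such a solution by applying the product
formula to the Hankel determinants of the numbers $(x\,\d/\d x)^nH(x_0)$. For the determinantal
approach to irrationality see \cite{Zu17}, and for its recent developments \cite{Bro26,FLSZ26}.
Passing from Taylor coefficients to plain derivatives is in the spirit of \cite{BR89}.

\medskip
Theorem~\ref{th2} is proved in Section~\ref{s2} and Theorem~\ref{th3} in Section~\ref{s3}; the two
sections are independent. Section~\ref{s4} records what we are unable to prove.

\section{Proof of the hypergeometric evaluations}
\label{s2}

In both cases we use modular units
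$$
A=q\prod_{n\ge1}(1-q^n)^{\alpha(n)},\qquad B=q\prod_{n\ge1}(1-q^n)^{\beta(n)}
$$
which satisfy
\begin{equation}
\frac1A-A+B-\frac1B=\kappa,\qquad \frac{\d A}{A(B+1/B)}=f\,\frac{\d q}q.
\label{param}
\end{equation}
Thus $x=-i/A$ and $y=i/B$ parameterise \eqref{curve} with $k=i\kappa$.

For $N=17$ take $\kappa=1$ and $\alpha+i\beta=\chi$, the character modulo~17 with $\chi(3)=i$.
Then \eqref{param} is \cite[Example~4]{Zu14}.

For $N=15$ take $\kappa=3$ and $\chi=\bigl(\frac\cdot5\bigr)$. Let
$\rho(\tau)=q^{1/5}\prod_{n\ge1}(1-q^n)^{\chi(n)}$ be the Rogers--Ramanujan continued fraction, and put
$A=\rho(\tau)^2\rho(3\tau)$, $B=\rho(3\tau)^2/\rho(\tau)$. Then
$$
\alpha(n)=\chi(n)(2-\mathbf1_{3\mid n}),\qquad\beta(n)=-\chi(n)(1+2\cdot\mathbf1_{3\mid n}).
$$
The first identity in \eqref{param} is L.\,J.~Rogers' modular equation \cite{Ro21}
$$
(v-u^3)(1+uv^3)=3u^2v^2,\qquad u=\rho(\tau),\quad v=\rho(3\tau),
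$$
divided by $u^2v^2$. As $\rho$ is modular for $\Gamma(5)$, a matrix in $\Gamma_1(5)$ with upper right
entry $b$ multiplies $\rho$ by $\exp(2\pi ib/5)$. Hence $A$ and $B$ are functions on $X_1(15)$.
This curve has genus~1, so the holomorphic differential of \eqref{curve} pulls back to a multiple of
$f\,\d q/q$, and the leading coefficients give the second identity. (In particular, the case $k=3i$ does admit
a parameterisation by modular units, contrary to a remark in \cite[Example~1]{Zu14}.)

In both cases $\alpha$ and $\beta$ are even, have period $N$ and vanish at multiples of~$p$.

\medskip
Put $\cO=\Z_p[[q]]$ and $g^\sigma(q)=g(q^p)$. For $g,h\in q^{\Z}\cO^\times$ define
$$
\lambda(g):=\frac1p\log\frac{g^p}{g^\sigma}\in\cO,\qquad
\eta_p(g,h):=\lambda(g)\,\frac{\d h}h-\frac{\lambda(h)}p\,\frac{\d g^\sigma}{g^\sigma}.
$$
This is the form familiar from explicit reciprocity laws and syntomic cohomology \cite{Ka91}.
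It takes products to sums in each argument. For a form $\Omega=\sum_{n\ge0}c_nq^n\,\d q/q$ with
bounded coefficients in $\Q_p$, write
$$
\langle\Omega\rangle:=\lim_{r\to\infty}c_{p^r}
$$
when the limit exists, and $\Omega\sim\Omega'$ if $\langle\Omega-\Omega'\rangle=0$. The relation $\sim$
is preserved by uniform limits, and $\d g\sim0$ for all $g\in\cO[1/p]$.

The first lemma collects standard properties of $\eta_p$. The next two compute $\langle\eta_p(A,B)\rangle$.

\begin{lemma}
\label{lem1}
\textup{(i)} $\eta_p(g,h)\sim-\eta_p(h,g)$.

\textup{(ii)} If $g\in q\cO^\times$, then $\eta_p(1-g,g)\sim0$.

\textup{(iii)} If $G\in p\cO$ and $\langle G\,\d h/h\rangle$ exists, then
$\langle\eta_p(\exp G,h)\rangle=(1-1/p)\langle G\,\d h/h\rangle$.
\end{lemma}

\begin{proof}
Since $\d\lambda(g)=\d g/g-p^{-1}\d g^\sigma/g^\sigma$, we have
$\eta_p(g,h)+\eta_p(h,g)=\d(\lambda(g)\lambda(h))$, which gives~(i).

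For (ii) put $\lambda=\lambda(g)$, so that $g^\sigma=g^p\exp(-p\lambda)$. Then $\eta_p(1-g,g)$ is the differential of
\begin{multline*}
-\Li_2(g)+\frac{\Li_2(g^\sigma)}{p^2}-\frac\lambda p\log(1-g^\sigma)
\\
=-\sum_{p\nmid n}\frac{g^n}{n^2}+\sum_{n\ge1}g^{pn}\,\frac{(1+pn\lambda)\exp(-pn\lambda)-1}{(pn)^2},
\end{multline*}
and every term on the right lies in~$\cO$.

For (iii) note that
$$
\eta_p(\exp G,h)+\d\biggl(\frac{\lambda(h)G^\sigma}p\biggr)
=G\,\frac{\d h}h-\frac{G^\sigma}{p^2}\,\frac{\d h^\sigma}{h^\sigma}.
$$
If $G\,\d h/h=\sum c_nq^n\,\d q/q$, then $G^\sigma\d h^\sigma/h^\sigma=p\sum c_nq^{pn}\,\d q/q$, and the claim follows.
\end{proof}

\begin{lemma}
\label{lem2}
With $w=1+16/\kappa^2$ we have
$$
\langle\eta_p(A,B)\rangle=-\frac\kappa2\Bigl(1-\frac1p\Bigr)\frac{R(w)}{F(w)}.
$$
\end{lemma}

\begin{proof}
Put $T=\sqrt{B/A}\in1+q\cO$ and
$$
S=AT,\qquad U=T-\frac1T,\qquad V=T+\frac1T,\qquad D=\Bigl(\frac1S-S\Bigr)U.
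$$
Then \eqref{param} becomes
\begin{equation}
\Bigl(S+\frac1S\Bigr)U=\kappa,\qquad\frac{\d T}{TD}=\frac f2\,\frac{\d q}q.
\label{ST}
\end{equation}
In particular $T=1+\kappa q/2+\dotsb$, so that $1-T$ and $1-T^2$ lie in $q\cO^\times$. Also $V\in\cO^\times$.

Let $z=1+\kappa^2/16$, which lies in $p\Z_p$, and let $\iota=\kappa/(4\sqrt{1-z})\in\Z_p$; then $\iota^2=-1$.
Square roots are given by the binomial series. From $D^2=\kappa^2-4U^2=16z-4V^2$ and $D|_{q=0}=\kappa$ we get
\begin{equation}
S=\frac{2U}{\kappa+D},\qquad\kappa=4\iota\sqrt{1-z},\qquad D=2\iota V\sqrt{1-4z/V^2}.
\label{deform}
\end{equation}
Keep $T$ and $\iota$ fixed and regard the right-hand sides as power series in~$z$. At $z=0$ the first becomes
$$
S_0=\frac U{\iota(V+2)}=\iota\,\frac{(1-T)^2}{1-T^2},
$$
and its logarithmic derivative with respect to $z$ is
$$
-\frac8{\kappa D}=\frac1{\sqrt{1-z}}\sum_{n\ge0}\binom{2n}n\frac{z^n}{V^{2n+1}}.
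$$
Hence $S=S_0\exp G$, where
$$
G=\sum_{n\ge0}\binom{2n}n\frac1{V^{2n+1}}\int_0^z\frac{t^n\,\d t}{\sqrt{1-t}}\in p\cO.
$$

Let $\Omega_n=V^{-2n-1}\,\d T/T$. The identity $\d(U/V^{2n})=8n\Omega_n-(2n-1)\Omega_{n-1}$ implies
$\Omega_n\sim\binom{2n}n16^{-n}\Omega_0$. Therefore
$$
\frac{\d T}{TD}\sim\frac{F(z)}{2\iota}\,\Omega_0,\qquad
G\,\frac{\d T}T\sim\int_0^z\frac{F(t)\,\d t}{\sqrt{1-t}}\cdot\Omega_0.
$$
Since $a_{p^r}=1$, the first relation and \eqref{ST} give $\langle\Omega_0\rangle=\iota/F(z)$.
Now $w=z/(z-1)$, and Pfaff's transformation reads $F(t/(t-1))=\sqrt{1-t}\,F(t)$. So the second relation gives
$$
\Bigl\langle G\,\frac{\d T}T\Bigr\rangle
=\frac\kappa{4\sqrt{1-z}\,F(z)}\int_0^z\frac{F(t)\,\d t}{\sqrt{1-t}}
=-\frac\kappa4\,\frac{R(w)}{F(w)}.
$$

We have $\eta_p(\iota,T)=0$, since $\iota^p=\iota$. Parts (i) and (ii) of Lemma~\ref{lem1}, with $g=1-T$ and
$g=1-T^2$, then show that $\eta_p(S_0,T)\sim0$. Thus
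$$
\eta_p(A,B)=\eta_p(S/T,ST)\sim2\eta_p(S,T)\sim2\eta_p(\exp G,T),
$$
and part (iii) completes the proof.
\end{proof}

The counting in the next lemma is a form of H.~Heilbronn's correspondence \cite{He69} between
continued fractions and the solutions of $m_1n_1+m_2n_2=n$.

\begin{lemma}
\label{lem3}
The symbols $[1/5]$ for $N=15$ and $[3/17]$ for $N=17$ are nonzero. With the scaling of Theorem~\textup{\ref{th2}},
$$
\langle\eta_p(A,B)\rangle=\begin{cases}
-\frac52L_5(E,0)&\text{if $N=15$},\\
-L_{17}(E,0)&\text{if $N=17$}.
\end{cases}
$$
\end{lemma}

\begin{proof}
We have
$$
\lambda(A)=-\sum_{\substack{m,n\ge1\\p\nmid m}}\frac{\alpha(n)}m\,q^{mn},\qquad
\frac{\d B}B=\biggl(1-\sum_{m,n\ge1}n\beta(n)q^{mn}\biggr)\frac{\d q}q.
$$
Only exponents prime to $p$ occur in $\lambda(A)$ and $\lambda(B)$. So for $r\ge1$ the second term of
$\eta_p(A,B)$ does not contribute to the coefficient $c_{p^r}$, and
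$$
c_{p^r}=\sum_{m_1n_1+m_2n_2=p^r}\alpha(n_1)\beta(n_2)\,\frac{n_2}{m_1},
$$
where all four variables are positive and prime to~$p$. Interchanging the indices and using
$n_1/m_2\equiv-n_2/m_1\pmod{p^r}$, we obtain
\begin{equation}
2c_{p^r}\equiv\sum_{m_1n_1+m_2n_2=p^r}\phi(n_1,n_2)\,\frac{n_2}{m_1}\pmod{p^r},
\label{quad}
\end{equation}
where $\phi(n_1,n_2):=\alpha(n_1)\beta(n_2)-\alpha(n_2)\beta(n_1)$. Explicitly,
$$
\phi(n_1,n_2)=\begin{cases}
5\chi(n_1n_2)(\mathbf1_{3\mid n_1}-\mathbf1_{3\mid n_2})&\text{if $N=15$},\\
\Im\bigl(\overline{\chi(n_1)}\chi(n_2)\bigr)&\text{if $N=17$}.
\end{cases}
$$
Thus $\phi$ is antisymmetric, even in each variable and zero when $p\mid n_1n_2$. Moreover,
\begin{equation}
\phi(dn_1,dn_2)=\phi(n_1,n_2)\quad\text{for $(d,N)=1$},\qquad
\sum_{j\bmod N}\phi(n_1,n_2+jn_1)=0.
\label{phi}
\end{equation}

Fix $t$ prime to~$p$. The formulas $m_1=tn_2-b_2p^r$ and $m_2=b_1p^r-tn_1$ give a bijection between the
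quadruples in \eqref{quad} with $m_1\equiv tn_2\pmod{p^r}$ and the pairs of fractions
\begin{equation}
\frac{b_2}{n_2}<\frac t{p^r}<\frac{b_1}{n_1},\qquad b_1n_2-b_2n_1=1,\quad n_1,n_2\ge1,
\label{farey}
\end{equation}
with $p\nmid n_1n_2$. Let $\Sigma(t/p^r)$ be the sum of $\phi(n_1,n_2)$ over the pairs \eqref{farey}. Then
\begin{equation}
2c_{p^r}\equiv\sum_{\substack{0<t<p^r\\p\nmid t}}t^{-1}\,\Sigma(t/p^r)\pmod{p^r}.
\label{riem}
\end{equation}

For each $\bigl(\begin{smallmatrix}b_1&b_2\\n_1&n_2\end{smallmatrix}\bigr)\in SL_2(\Z)$, give the geodesic from
$b_2/n_2$ to $b_1/n_1$ the weight $\phi(n_1,n_2)$. Reversing a geodesic changes the sign of its weight.
By \eqref{phi} the weights are $\Gamma_0(N)$-invariant and define a closed 1-chain $\mathcal Z$ on $X_0(N)$.
This cycle is invariant under $\tau\mapsto-\bar\tau$ and avoids the cusps with denominator divisible by~$p$.
With a suitable orientation, $\Sigma(t/p^r)$ is the intersection number of $\mathcal Z$ with the vertical
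path from $i\infty$ to $t/p^r$.

Intersection with $\mathcal Z$ is a linear form on $H_1(X_0(N),\Q)$ which is odd under complex conjugation.
As $X_0(N)$ has genus~1, it is $C$ times the form $\Im(2\pi i\int f\,\d\tau)/\Omega^-$ for some $C\in\Q$.
Since $N$ is squarefree, all the fractions $t/p^r$ represent the same cusp, so the difference of any two of
our paths is closed. Hence $\Sigma(t/p^r)-C[t/p^r]$ does not depend on $t$ or~$r$. Being odd in~$t$, it is zero.
Now \eqref{riem} gives $\langle\eta_p(A,B)\rangle=\frac12CL_p(E,0)$.

For the fraction $1/5$ the pairs $(n_1,n_2)$ in \eqref{farey} are $(n,1)$ with $n\le4$, and $\Sigma(1/5)=-5$.
For $3/17$ they are $(n,1)$ with $n\le5$, $(5,6)$ and $(11,6)$, and $\Sigma(3/17)=-2$.
So the two symbols are nonzero, and after scaling $C=-5$ and $C=-2$, respectively.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{th2}}]
Lemmas~\ref{lem2} and~\ref{lem3} give the formulas for $L_p(E,0)$. It remains to recall the functional equation.
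Put $N'=N/p$ and, for $t$ prime to~$p$, solve $N'tt'-bp^r=1$. The Atkin--Lehner matrix
$\bigl(\begin{smallmatrix}N't&b\\N'p^r&N't'\end{smallmatrix}\bigr)$ maps $i\infty$ to $t/p^r$ and $-t'/p^r$ to~$i\infty$.
It preserves $f(\tau)\,\d\tau$; for $N=15$ this is because its eigenvalue is $-a_3=1$.
Hence $[t/p^r]=-[-t'/p^r]=[t'/p^r]$. As $t^{-1}\equiv N't'\pmod{p^r}$, we conclude that $L_p(E,0)=N'L_p(E,2)$.
\end{proof}

\section{Proof of the linear independence}
\label{s3}

Let $p$, $e$, $M$ and $w$ be as in Theorem~\ref{th3}. Take integers $a,b,c$, not all zero, and put
$$
h=\max\{|a|,|b|,|c|\},\qquad\delta=aF(w)+bF'(w)-cR(w).
$$
All constants and all terms $o(n^2)$ below are independent of $a,b,c$.

The series $F(u)$ is annihilated by $\mathcal D=\frac{\d}{\d u}\,u(1-u)\,\frac{\d}{\d u}-\frac14$.
Define a nonzero series $H\in\Q[[u-w]]$ by
\begin{equation}
\mathcal DH=\frac c{1-u},\qquad
H\big|_{u=w}=-\frac b{w(1-w)},\qquad\frac{\d H}{\d u}\bigg|_{u=w}=\frac a{w(1-w)}.
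\label{defH}
\end{equation}
We regard $H$ as a function $H(x)$ of $x=1-u$ near $x_0=1-w=-16/M$. With $\theta=x\,\d/\d x$, the equation reads
$\bigl(\theta^2-x(\theta+\frac12)^2\bigr)H=c$, and so
\begin{equation}
\theta^3H=x(\theta+\tfrac12)^2(\theta+1)H.
\label{ode}
\end{equation}
Define a linear form $\Lambda$ on $\Q[\nu]$ by $\Lambda(\varphi)=(\varphi(\theta)H)(x_0)$.
Applying $\varphi(\theta)$ to \eqref{ode} gives
\begin{equation}
\Lambda\bigl(\nu^3\varphi(\nu)\bigr)=x_0\,\Lambda\bigl((\nu+\tfrac12)^2(\nu+1)\varphi(\nu+1)\bigr).
\label{rel}
\end{equation}
By induction on $j$,
\begin{equation}
\Lambda\bigl(P_j(\nu)^3\varphi(\nu)\bigr)=x_0^j\,\Lambda\bigl(Q_j(\nu)\varphi(\nu+j)\bigr),
\label{relj}
\end{equation}
where
$$
P_j(\nu):=\prod_{i=0}^{j-1}(\nu-i),\qquad Q_j(\nu):=\prod_{i=0}^{j-1}(\nu+i+\tfrac12)^2(\nu+i+1).
$$
In terms of $y=p^{-e}$ we have $x_0=-16y/(1-16y)$, and \eqref{rel} says that $\Lambda$ kills the monic polynomials
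\begin{equation}
(1-16y)\nu^{j+3}+4y(2\nu+1)^2(\nu+1)^{j+1},\qquad j\ge0.
\label{monic}
\end{equation}
After multiplying $a,b,c$ by a fixed positive integer, we may assume that $\Lambda(1)$, $\Lambda(\nu)$ and
$\Lambda(\nu^2)$ are integers. Then $\Lambda(\Z[\nu])\subset\Z[1/p]$.

We shall apply the product formula to the rational numbers
\begin{equation}
\Delta_n:=\det_{0\le i,j<n}\Lambda\biggl(\binom\nu i\binom\nu j\biggr)
=\frac{\det_{0\le i,j<n}\Lambda(\nu^{i+j})}{\prod_{i<n}i!^2},\qquad\Delta_0:=1.
\label{Delta}
\end{equation}
By Taylor's formula, the entries of the first matrix have the generating function
\begin{equation}
\sum_{i,j\ge0}\Lambda\biggl(\binom\nu i\binom\nu j\biggr)X^iY^j=H\bigl(x_0(1+X)(1+Y)\bigr).
\label{kernel}
\end{equation}

\begin{lemma}
\label{lem4}
No three consecutive numbers $\Delta_n$ vanish.
\end{lemma}

\begin{proof}
Otherwise there is an $n\ge0$ with $\Delta_n\ne0$ and $\Delta_{n+1}=\Delta_{n+2}=\Delta_{n+3}=0$.
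Let $W$ be the monic polynomial of degree $n$ with $\Lambda(W\nu^j)=0$ for $j<n$.
Suppose that $l\ge0$ is the least integer with $\Lambda(W\nu^{n+l})\ne0$. In the basis
$1,\dots,\nu^{n-1},W,\nu W,\dots,\nu^lW$, the matrix of the form $\Lambda(\varphi\psi)$ is block diagonal,
and its second block is antitriangular with nonzero antidiagonal. So $\Delta_{n+l+1}\ne0$, and $l\ge3$.
Consequently $\Lambda(W\nu^j)=0$ for $j\le n+2$.

Now \eqref{rel} with $\varphi=\nu^jW(\nu)W(\nu-1)$ shows that $\Lambda$ kills the product of $W$ and
$$
\nu^{j+3}W(\nu-1)-x_0(\nu+\tfrac12)^2(\nu+1)^{j+1}W(\nu+1).
$$
This polynomial has degree exactly $n+j+3$, since $x_0\ne1$. Hence $\Lambda$ kills all multiples of~$W$,
that is, $W(\theta)H=0$. So $H$ is a finite sum of powers $x^s$ multiplied by nonzero polynomials in $\log x$.
By \eqref{ode}, an exponent $s$ of least real part equals~$0$, while one of greatest real part equals
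$-\frac12$ or~$-1$. This is a contradiction.
\end{proof}

The next two lemmas estimate $\Delta_n$ at the infinite place and at~$p$.

\begin{lemma}
\label{lem5}
Put $\varrho=\log16$ if $M=1$, and $\varrho=2$ otherwise. Then
$$
\log|\Delta_n|\le n\log h-n^2\log\varrho+o(n^2).
$$
\end{lemma}

\begin{proof}
Equation \eqref{ode} is singular only at $x=0,1,\infty$, and $x_0<0$. So $H(x_0\exp v)$ continues
holomorphically to the strip $|\Im v|<\pi$. If $M=1$, it also continues to the halfplane $\Re v>-\log16$. Put
$$
v(t)=\frac{t\log16}{1-t}\quad\text{if $M=1$},\qquad v(t)=\log\frac{1+t}{1-t}\quad\text{otherwise}.
$$
These functions map the unit disc onto $\Re v>-\frac12\log16$ and $|\Im v|<\frac\pi2$, respectively, and $v'(0)=\varrho$.
Therefore
$$
H\bigl(x_0\exp(v(t_1)+v(t_2))\bigr)=\sum_{i,j\ge0}c_{ij}t_1^it_2^j
$$
is holomorphic in the unit bidisc. As $H$ depends linearly on $a,b,c$, we have $|c_{ij}|\le C_rh\,r^{-i-j}$ for each $r<1$.

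The substitution $X=\exp v(t_1)-1$, $Y=\exp v(t_2)-1$ multiplies the coefficient matrix of \eqref{kernel} on both
sides by triangular matrices with diagonal $1,\varrho,\varrho^2,\dots$. Hence
$$
\varrho^{n(n-1)}|\Delta_n|=\Bigl|\det_{0\le i,j<n}c_{ij}\Bigr|\le n!\,(C_rh)^nr^{-n(n-1)},
$$
and $r$ can be taken arbitrarily close to~1.
\end{proof}

\begin{lemma}
\label{lem6}
If $|\delta|_p\le p^{-2en}$, then $\log|\Delta_n|_p\le o(n^2)$.
\end{lemma}

\begin{proof}
A second solution annihilated by $\mathcal D$ is $\widetilde F=F\log(u/w)+F_1$, where
$$
F_1(u)=4\sum_{j\ge1}\binom{2j}j^2\Bigl(1-\frac12+\dots+\frac1{2j-1}-\frac1{2j}\Bigr)\Bigl(\frac u{16}\Bigr)^j,
$$
and $u(1-u)(F\widetilde F'-F'\widetilde F)=1$. Variation of constants, followed by integration by parts, gives the power series
$$
H_1=F_1R+F\int_0^u\biggl(\frac{R(t)}t-\frac{F_1(t)}{1-t}\biggr)\d t,
$$
which satisfies $\mathcal DH_1=1/(1-u)$ and $u(1-u)(FH_1'-F'H_1)=R$.

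The series $F$, $F_1$ and $H_1$ converge for $|u|_p<1$, which is the disc $|x-x_0|_p<1$. The logarithm $\log(u/w)$
converges for $|x-x_0|_p<p^{-e}$. By \eqref{defH}, the value of $u(1-u)(F\,\d H/\d u-F'H)$ at $u=w$ is $cR(w)+\delta$. Therefore
$$
H=cH_1+c'F+\delta\widetilde F
$$
for some $c'\in\Q_p$. Evaluating at $u=w$ shows that $|c'|_p$ is bounded, because $F(w)$ is a unit.
For each $r<1$, the coefficient of $(x-x_0)^l$ in $H$ thus has $p$-adic absolute value at most
$C_rr^{-l}\max\{1,|\delta|_p\,p^{el}\}$. This equals $C_rr^{-l}$ when $l\le2n$.

Since $x_0\in\Z_p$, formula \eqref{kernel} bounds the $(i,j)$ entry of our matrix by $C_rr^{-i-j}$.
So $|\Delta_n|_p\le C_r^nr^{-n(n-1)}$, and the lemma follows.
\end{proof}

For the other primes we need a crude estimate valid at all of them, and a sharper one for large primes.
Write $d_j=\operatorname{lcm}(1,\dots,j)$.

\begin{lemma}
\label{lem7}
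We have $d_{4n}^{3n}\Delta_n\in M^{s_n}\Z[1/p]$, where $s_n=\sum_{i<n}\lfloor i/3\rfloor=n^2/6+O(n)$.
\end{lemma}

\begin{proof}
Treat $y$ as an indeterminate. Keep the integers $\Lambda(1),\Lambda(\nu),\Lambda(\nu^2)$, and define $\Lambda$ with
values in $\Q[y]$ by requiring that it kill the polynomials \eqref{monic}. For $j\ge1$, reduction modulo their span gives
$$
\binom\nu j\equiv c_0+c_1\nu+c_2\nu^2,\qquad c_i\in\Q[y],\quad\deg c_i\le j.
$$
We claim that $d^3c_i\in\Z[y]$, where $d=d_{2j}$.

Put $z=-y/(1-16y)$, so that $\Z[[z]]=\Z[[y]]$, and define
$$
\Phi(\varphi)=\sum_{l\ge0}\varphi(l+\epsilon)\,g_l(\epsilon)\,z^l,\qquad
g_l(\epsilon)=\binom{2l}l^2\prod_{i=1}^l\biggl(\frac{1+2\epsilon/(2i-1)}{1+\epsilon/i}\biggr)^2.
$$
Since $(l+1+\epsilon)^2g_{l+1}=16(l+\frac12+\epsilon)^2g_l$, the sum telescopes on the polynomials \eqref{monic},
and $\Phi$ kills them modulo~$\epsilon^3$. Hence
$$
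\Phi\biggl(\binom\nu j\biggr)\equiv c_0\Phi(1)+c_1\Phi(\nu)+c_2\Phi(\nu^2)\pmod{\epsilon^3}.
$$
The coefficients of $1,\epsilon,\epsilon^2$ give three linear equations for the~$c_i$. Their determinant is the
Wronskian, with respect to~$\theta$, of the Frobenius solutions of \eqref{ode} with $x=16z$.
By Liouville's formula it equals $(1-16z)^{-2}$, a unit of $\Z[[z]]$.

For $l\le j$, both $g_l(d\epsilon)$ and $\binom{l+d\epsilon}j=\sum_i\binom l{j-i}\binom{d\epsilon}i$ lie in $\Z[[\epsilon]]$.
So, modulo $z^{j+1}$, the three equations have integral coefficients after multiplication by $1$, $d$ and~$d^2$.
By Cramer's rule $d^3c_i$ is integral modulo $y^{j+1}$. As $\deg c_i\le j$, the claim follows.

For $i,j<n$, the product $\binom\nu i\binom\nu j$ is an integral combination of the $\binom\nu l$ with $l<2n$.
Therefore $d_{4n}^{3n}\Delta_n\in\Z[y]$.

Next, \eqref{relj} with $x_0=-16y/(1-16y)$ shows that $(1-16y)^j$ divides $\Lambda(Q_j\varphi)$ in $\Q[y]$ for every~$\varphi$.
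In the second determinant of \eqref{Delta}, replace the polynomial $\nu^i$ indexing row $i$ by the monic polynomial
$\nu^{i-3j}Q_j$, where $j=\lfloor i/3\rfloor$. This shows that $(1-16y)^{s_n}$ divides $\Delta_n$ in $\Q[y]$.
By Gauss's lemma it divides $d_{4n}^{3n}\Delta_n$ in $\Z[y]$. Finally, $1-16y=M/p^e$ at $y=p^{-e}$.
\end{proof}

\begin{lemma}
\label{lem8}
If $\ell>\sqrt n$ is a prime not dividing $2pM$, then
$$
-\operatorname{ord}_\ell\Delta_n\le n+\frac n\ell+\frac{\ell+1}2.
$$
\end{lemma}

\begin{proof}
In $\Z_\ell[\nu]$ consider the ideals $\fm_s=(\ell,\nu-s)$ for $0\le s<\ell$, and their product $I=(\ell,\varpi)$,
where $\varpi=\nu^\ell-\nu$. Recall that $\Lambda$ maps $\Z_\ell[\nu]$ to~$\Z_\ell$.

Let $i\ge3$ and $\psi\in\Z_\ell[\nu]$, and apply \eqref{relj} with $j=\ell$ and $\varphi=\varpi^{i-3}\psi$.
On each side, the argument of $\Lambda$ is a product of $i$ polynomials congruent to $\varpi$ and one congruent to
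$\psi$ modulo~$\ell$. So both arguments lie in $\varpi^i\psi+\ell I^{i-1}$. The number
$1-x_0^\ell\equiv1-x_0=p^e/M\pmod\ell$ is a unit, whence $\Lambda(\varpi^i\psi)\in\ell\Lambda(I^{i-1})$.
As $I^i=(\varpi^i)+\ell I^{i-1}$, induction gives
$$
\Lambda(I^{j+2})\subset\ell^j\Z_\ell\qquad\text{for all $j\ge0$}.
$$

Modulo $\ell^j$, the Chinese remainder theorem now splits $\Lambda$ as $\sum_s\Lambda_s$, where $\Lambda_s$ factors through
$\Z_\ell[\nu]/\fm_s^{j+2}$. The shift $\nu\mapsto\nu+1$ maps $\fm_s$ onto $\fm_{s-1}$, so \eqref{rel} gives
$$
\Lambda_s\bigl(\nu^3\varphi(\nu)\bigr)=x_0\,\Lambda_{s-1}\bigl((\nu+\tfrac12)^2(\nu+1)\varphi(\nu+1)\bigr),\qquad0<s<\ell.
$$
Here $\nu$ is invertible modulo $\fm_s^{j+2}$. For $s=(\ell+1)/2$ we have $\nu+\frac12\in\fm_{s-1}$, so $\Lambda_s$
vanishes on~$\fm_s^j$. The same relation then passes this property to every larger $s<\ell$. We have shown that
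\begin{equation}
\varphi\in\bigcap_{s<\ell/2}\fm_s^{j+2}\cap\bigcap_{s>\ell/2}\fm_s^j
\quad\Longrightarrow\quad\Lambda(\varphi)\in\ell^j\Z_\ell.
\label{local}
\end{equation}

Put $\varepsilon_i=1$ if the fractional part of $i/\ell$ is less than $\frac12$, and $\varepsilon_i=0$ otherwise.
The polynomial $P_i$ lies in $\fm_s^{\lfloor i/\ell\rfloor}$ for all~$s$, and in
$\fm_s^{\lfloor i/\ell\rfloor+1-\varepsilon_i}$ for $s<\ell/2$. So \eqref{local} gives
$$
\operatorname{ord}_\ell\Lambda(P_iP_j)\ge\lfloor i/\ell\rfloor+\lfloor j/\ell\rfloor-\varepsilon_i-\varepsilon_j;
$$
the inequality is trivial when its right-hand side is negative. For $i<n<\ell^2$ we have
$\operatorname{ord}_\ell i!=\lfloor i/\ell\rfloor$. Since $\binom\nu i=P_i/i!$, it follows that
$-\operatorname{ord}_\ell\Delta_n\le2\sum_{i<n}\varepsilon_i$.
Each full period of length $\ell$ contributes $\ell+1$ to this bound, and a final period of length $r<\ell$
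contributes at most $r+(\ell+1)/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{th3}}]
Let $n>(2pM)^2$ and $\Delta_n\ne0$. We divide the primes $\ell\ne p$ into three ranges.
By Lemma~\ref{lem7}, $\log|\Delta_n|_\ell\le3n\log4n+s_n\log|M|_\ell$, so that
$$
\sum_{\substack{\ell\le\sqrt n\\\ell\ne p}}\log|\Delta_n|_\ell\le-\frac{n^2}6\log M+o(n^2).
$$
By Lemma~\ref{lem8} and the prime number theorem,
$$
\sum_{\sqrt n<\ell\le n/2}\log|\Delta_n|_\ell\le\int_0^{n/2}\Bigl(n+\frac t2\Bigr)\d t+o(n^2)=\frac9{16}n^2+o(n^2).
$$
For $\ell>n/2$ we use only that the numerator of the last fraction in \eqref{Delta} is $\ell$-integral:
$$
\sum_{\ell>n/2}\log|\Delta_n|_\ell\le\sum_{n/2<\ell<n}2(n-\ell)\log\ell=\frac14n^2+o(n^2).
$$
Note that $\gamma=\log\varrho+\frac16\log M-\frac9{16}-\frac14$. If $|\delta|_p\le p^{-2en}$, these estimates,
Lemmas~\ref{lem5} and~\ref{lem6} and the product formula give
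\begin{equation}
0\le n\log h-\gamma n^2+o(n^2).
\label{final}
\end{equation}

Given $\vartheta$, fix $0<\gamma'<\gamma$ with $\vartheta>2\log p^e/\gamma'$. By Lemma~\ref{lem4} there is an $n$ with
$\Delta_n\ne0$ and $0\le n-(\log h)/\gamma'<3$. When $h$ is large, \eqref{final} fails for this~$n$. Therefore
$$
|\delta|_p>p^{-2en}>p^{-6e}\,h^{-2\log p^e/\gamma'}.
$$
For large $h$ this implies the required bound, even after the rescaling of $a,b,c$ made at the start.
Linear independence follows, since a relation could be multiplied by arbitrarily large integers.
\end{proof}

\section{Other curves}
\label{s4}

Theorem~\ref{th3} concerns infinitely many members of the family \eqref{curve}, namely those with $k^2=16-p^e<0$.
The $p$-adic Beilinson conjecture suggests that, for each of them, the irrational number $R(w)/F(w)$ is a rational
multiple of the corresponding $p$-adic $L$-value at $s=0$. This would give irrational $L$-values for every odd
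prime~$p$. We can prove the identity only for $k=i$ and $k=3i$. The general case is the $p$-adic counterpart of
Boyd's conjecture, and we have no proof of either. The argument of Section~\ref{s2} needs modular units, and only
finitely many elliptic curves over $\Q$ are parameterised by them at the level of the conductor \cite{Br16}.

The prime $p=3$ in conductor~15, and the curves of conductors 24, 40 and~56 in \cite{Zu14}, lie outside the range
of Theorem~\ref{th3}. The proof also says nothing about the irrationality of the real Mahler measures, or about
transcendence.

\end{document}
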